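\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\fy}{\varphi}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Soliton resolution for exterior wave maps in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the long-time behavior of every finite energy equivariant wave map outside a ball in $\R^d$, for all $d\ge2$, all equivariance classes, all degrees, and general rotationally symmetric targets. For $d\ge3$ the map scatters to the unique harmonic map in its class. For $d=2$ it splits into a linear wave and finitely many harmonic maps, which expand to infinity at separated scales.
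\end{abstract}

\maketitle

\section{Introduction}

A wave map is a critical point of the action $\int(|\nabla U|^2-|\p_tU|^2)\,dx\,dt$ among maps $U$ from Minkowski space into a Riemannian manifold. Suppose that the target is rotationally symmetric, with metric $d\psi^2+g(\psi)^2d\omega^2$. An equivariant map sends the point with polar coordinates $(r,\omega)$ to $(\psi(t,r),\Omega(\omega))$, where the components of $\Omega$ are spherical harmonics of degree $\ell\ge1$. We remove the unit ball from $\R^d$, $d\ge2$, and require its boundary to be mapped to the pole $\psi=0$. With
\[
\kappa:=\ell(\ell+d-2),\qquad F:=\tfrac{\kappa}{2}g^2,\qquad f:=F',
\]
this gives the problem
\begin{equation}\label{WM}
\psi_{tt}-\psi_{rr}-\frac{d-1}{r}\psi_r+\frac{f(\psi)}{r^2}=0,\quad r>1,\qquad \psi(t,1)=0.
\end{equation}
Throughout, $g\in C^\infty(\R)$, $\ZZ:=g^{-1}(0)$, and
\begin{equation}\label{g}
0\in\ZZ,\qquad |g'|=1\text{ and }g''=0\text{ on }\ZZ,\qquad \int_0^\infty|g|=\int_{-\infty}^0|g|=\infty.
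\end{equation}
The conditions on $\ZZ$ hold whenever the target is smooth at its poles. Thus \eqref{g} covers every smooth rotationally symmetric metric on a sphere, as well as hyperbolic space. The round sphere is $g=\sin$.

Solutions conserve the energy
\[
\E(\vec\psi)=\int_1^\infty e\,dr,\qquad e:=\Big(\frac12\psi_t^2+\frac12\psi_r^2+\frac{F(\psi)}{r^2}\Big)r^{d-1},
\]
where $\vec\psi=(\psi,\psi_t)$. If it is finite, then $\xi:=\psi(t,\infty)$ belongs to $\ZZ$ and is independent of $t$. For the round sphere $\xi=n\pi$, and $n$ is called the degree. Errors will be measured in the norm
\[
\|(\phi_0,\phi_1)\|_{\HH}^2:=\int_1^\infty\Big(\phi_1^2+(\p_r\phi_0)^2+\frac{\kappa\phi_0^2}{r^2}\Big)r^{d-1}\,dr.
\]
By a \emph{linear wave} we mean a solution, with finite $\HH$ norm, of
\begin{equation}\label{lin}
\fy_{tt}-\fy_{rr}-\frac{d-1}{r}\fy_r+\frac{\kappa}{r^2}\fy=0,\quad r>1,\qquad\fy(t,1)=0.
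\end{equation}

For $d=3$ and $g=\sin$, Bizo\'n, Chmaj and Maliborski \cite{BCM} conjectured on numerical grounds that each solution relaxes to the harmonic map of the same degree. Lawrie and Schlag \cite{LS} proved this for $\ell=1$, $n=0$, and for $n\ge1$ near the harmonic map. Kenig, Lawrie and Schlag \cite{KLS} removed the smallness condition, and Kenig, Lawrie, Liu and Schlag \cite{KLLS} treated all $\ell$. Related results in three dimensions concern wormholes \cite{Rod}, power nonlinearities outside a ball \cite{DY}, and the Skyrme model \cite{Jeong}. The proofs in \cite{KLS,KLLS} use the channels of energy of Duyckaerts, Kenig and Merle \cite{DKM} for radial free waves in dimension $d+2\ell$. The underlying inequality fails in even dimensions \cite{CKS}. We know of no earlier large data resolution theorem for \eqref{WM} with $d\ne3$.

\begin{thm}\label{main}
Let $d\ge3$, $\ell\ge1$ and $\xi\in\ZZ$. Then \eqref{WM} has exactly one finite energy stationary solution $Q_\xi$ with $Q_\xi(\infty)=\xi$. For every finite energy solution with $\psi(t,\infty)=\xi$ there is a linear wave $\fy$ such that
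\[
\vec\psi(t)=(Q_\xi,0)+\vec\fy(t)+o_{\HH}(1),\qquad t\to\infty.
\]
\end{thm}

For $d=2$ this statement is false whenever $\xi\ne0$, since the only finite energy stationary solution of \eqref{WM} is zero. The degree must then be carried by harmonic maps of the whole plane. We call these \emph{bubbles}. They are the solutions of $rQ'=\pm\ell|g(Q)|$ on $(0,\infty)$ that join two consecutive points of $\ZZ$. For $g=\sin$ they are $m\pi\pm2\arctan((r/\la)^\ell)$, and each has energy $2\ell$.

\begin{thm}\label{main2}
Let $d=2$, $\ell\ge1$, and let $\psi$ be a finite energy solution of \eqref{WM} with $\psi(t,\infty)=\xi$. There exist a linear wave $\fy$, an integer $N\ge0$, points $0=\xi_0,\xi_1,\dots,\xi_N=\xi$ of $\ZZ$, bubbles $Q_j$ with $Q_j(0)=\xi_{j-1}$, $Q_j(\infty)=\xi_j$, and $C^1$ functions $\la_j$ such that, as $t\to\infty$,
\[
\vec\psi(t)=\sum_{j=1}^N\big(Q_j(\cdot/\la_j(t))-\xi_{j-1},\,0\big)+\vec\fy(t)+o_{\HH}(1),
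\]
\[
1\ll\la_1(t)\ll\dots\ll\la_N(t)\ll t.
\]
Moreover, $\E(\vec\psi)=\sum_j\E(Q_j)+\frac12\|\vec\fy\|_{\HH}^2$, where $\E(Q_j)$ is computed over $(0,\infty)$.
\end{thm}

In particular, if $\xi=0$, the energy in any compact set tends to zero for all $d\ge2$ and $\ell\ge1$. This is the conclusion of \cite[Theorem 1.1]{LS}. For $d=2$ it holds for every $\xi$. For $d=2$ and $g=\sin$ one has $N\ge|n|$, with equality if $\E<2\ell(|n|+2)$. We do not determine whether $N>|n|$ can occur at higher energies.

The closest precedent for Theorem \ref{main2} is the resolution theorem on $\R^{1+2}$ without an obstacle. It is due to Duyckaerts, Kenig, Martel and Merle \cite{DKMM} for $\ell=1$ and to Jendrej and Lawrie \cite{JL} for all $\ell$, following the sequential results of C\^ote \cite{Cote} and Jia and Kenig \cite{JK}. Expanding chains of bubbles are studied formally and numerically on a wormhole in \cite{BJM}.

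We use none of these theorems, and no Strichartz estimates, profile decompositions or channel inequalities. Integration along characteristics shows that every limit of $\psi$ at late times, at any scale, obeys a scale invariant Lipschitz bound. The heart of the paper is the proof that solutions with this bound are stationary. We blow such a solution down at spatial infinity and obtain a solution of the linearized equation which is a polynomial in $t$. For $d\ge3$ it is bounded, hence constant in $t$. For $d=2$ the polynomial turns out to be the $\ell$-th power of the scale of the outermost bubble, and the virial identity forces that scale to be convex. This again makes the polynomial constant. The resulting decay in $r$ implies stationarity.

Several ingredients come from earlier work. Radiation fields go back to Friedlander \cite{Fr}, and characteristic estimates for symmetric waves appear in \cite{ChT,ShT,Shen}. Rigidity of non-radiative solutions is the theme of \cite{DKM,DKMM}. The polynomial solutions, and the resonant one among them, are central to the classification of Collot, Duyckaerts, Kenig and Merle \cite{CDKM}. The multiplier $f(\psi)$ of Section \ref{sec:energy} is taken from \cite{JK}. Case (B) of Proposition \ref{rigid} is a version of the inelasticity results of \cite{DKMM,JL} for solutions that may be singular at $r=0$.

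\section{Well-posedness and radiation fields}

Set $\al:=(d-2)/2$ and $\nu:=\ell+\al\ge1$, so that $\nu^2=\kappa+\al^2$. Let $\Gamma(x):=\int_0^x|g|$. Since $e\ge\sqrt\kappa\,|g(\psi)\psi_r|$,
\begin{equation}\label{Gamma}
|\Gamma(\psi(r'))-\Gamma(\psi(r))|\le\kappa^{-1/2}\int_r^{r'}e,\qquad 1\le r<r'.
\end{equation}
Hence a finite energy function with $\psi(1)=0$ is bounded in terms of $\E$ and has a limit $\xi\in\ZZ$. For $d\ge3$, Cauchy--Schwarz gives in addition $|\psi-\xi|\le Cr^{-\al}$.

The function $f$ is Lipschitz on bounded sets and $r\ge1$. So the Duhamel argument of \cite[Proposition 2.1]{LS} yields a unique solution for all $t\in\R$, with $\vec\psi-(\xi,0)\in C(\R;\HH)$ and constant energy. By approximation with smooth solutions, the local identities used below hold in the sense of distributions, and
\begin{equation}\label{fsp}
\int_{R+|t|}^\infty e(t,r)\,dr\le\int_R^\infty e(0,r)\,dr,\qquad R\ge1.
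\end{equation}

From now on $\psi$ is a fixed solution, and constants may depend on it. The function $v:=r^\al(\psi-\xi)$ is bounded on $\R\times[1,\infty)$ and solves
\begin{equation}\label{v}
v_{tt}-v_{rr}-\frac{v_r}{r}+\frac{h(r,v)}{r^2}=0,\qquad h(r,v):=\al^2v+r^\al f(\xi+r^{-\al}v).
\end{equation}
By \eqref{g}, $f'(\xi)=\kappa$ and $f''(\xi)=0$. Therefore, for bounded $v$ and $r\ge1$,
\begin{equation}\label{h}
|h-\nu^2v|\le Cr^{-2\al}|v|^3,\qquad |h_v-\nu^2|\le Cr^{-2\al}v^2.
\end{equation}
If $d=2$, then $h$ is independent of $r$ and \eqref{h} holds for all $r>0$. The linearization of \eqref{v} is
\begin{equation}\label{vlin}
\phi_{tt}-\phi_{rr}-\frac{\phi_r}{r}+\frac{\nu^2}{r^2}\phi=0.
\end{equation}
We write $\nabla=(\p_t,\p_r)$ and introduce the scale invariant operators
\[
D_\pm v:=r(v_t\mp v_r)\mp\frac v2,\qquad
I_\pm[H](t,r):=\pm\int_1^\infty H\big(t\pm(\sigma-1)r,\sigma r\big)\frac{d\sigma}{\sigma^{3/2}}.
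\]
Note that $I_\pm$ integrate over the two light rays going outward from $(t,r)$.

\begin{lem}\label{rad}
Let $H:=h(r,v)-v/4$. There exist $G_\pm\in L^2(\R)$ such that, for every $t$ and almost every $r>1$,
\begin{equation}\label{ray}
D_\pm v(t,r)=r^{1/2}G_\pm(t\mp r)+I_\pm[H](t,r).
\end{equation}
\end{lem}

\begin{proof}
The function $w:=r^{1/2}v$ satisfies $w_{tt}-w_{rr}=-r^{-3/2}H$ and $w_t\mp w_r=r^{-1/2}D_\pm v$. Since $H$ is bounded, $r^{-1/2}(D_\pm v-I_\pm[H])$ is well defined, and it is annihilated by $\p_t\pm\p_r$. It is continuous in $t$ with values in $L^2_{\rm loc}$, which gives \eqref{ray} with $G_\pm\in L^2_{\rm loc}$. Moreover,
\[
G_\pm(t\mp r)=r^{(d-1)/2}(\psi_t\mp\psi_r)(t,r)+O(r^{-1/2}).
\]
Let $t\to\pm\infty$ with $t\mp r$ in a bounded interval $J$. This gives $\|G_\pm\|_{L^2(J)}^2\le4\E$ for every $J$.
\end{proof}

Given $G\in L^2(\R)$ and a function $u(t,r)$, set
\[
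\delta_G[u]:=\big(r^{\frac{d-1}2}u_t-\tfrac12G(t-r)\big)^2+\big(r^{\frac{d-1}2}u_r+\tfrac12G(t-r)\big)^2+r^{d-3}u^2.
\]

\begin{lem}\label{linwave}
For each $G\in L^2(\R)$ there is a linear wave $\fy$ with $\int_1^\infty\delta_G[\fy]\,dr\to0$ as $t\to\infty$. It satisfies $\|\vec\fy\|_\HH^2=\frac12\|G\|_2^2$.
\end{lem}

\begin{proof}
The norm identity follows from the first assertion and conservation of $\|\vec\fy\|_\HH$. By linearity and density we may thus assume $G=2k'$ with $k\in C_0^\infty(\R)$. For large $t$, the function $r^{-(d-1)/2}k(t-r)$ vanishes near $r=1$. It solves \eqref{lin} up to an error of size $O(t^{-2})$ in $L^2(r^{d-1}dr)$. Duhamel's formula, integrated from $t=\infty$, removes this error with a correction that is $o_\HH(1)$.
\end{proof}

\section{Compactness}

A solution $V$ of \eqref{v} or \eqref{vlin} on $\R\times(r_0,\infty)$ will be called \emph{non-radiative} if it is locally Lipschitz and
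\begin{equation}\label{nonrad}
\sup\big(|V|+r|\nabla V|\big)<\infty.
\end{equation}
No condition is imposed at $r=0$ when $r_0=0$. Three cases will arise.
\begin{itemize}
\item[(A)] $r_0=1$, $V$ solves \eqref{v}, and $V(t,1)=-\xi$.
\item[(B)] $r_0=0$, $d=2$, and $V$ solves \eqref{v}.
\item[(C)] $r_0=0$, $d\ge3$, and $V$ solves \eqref{vlin}.
\end{itemize}
In (A) and (B) we also require that the energy of $\Psi:=\xi+r^{-\al}V$ over $(r_0,\infty)$ be bounded uniformly in $t$.

\begin{prop}\label{compact}
Let $t_n\to\infty$, and let either $\rho_n\equiv1$ or $\rho_n\to\infty$. Along a subsequence, $v_n(t,r):=v(t_n+\rho_nt,\rho_nr)$ converges locally uniformly to a non-radiative solution $V$. It is of type {\rm(A)} if $\rho_n\equiv1$, and then the convergence holds up to $r=1$. Otherwise it is of type {\rm(B)} or {\rm(C)}. If $\rho_n/t_n\to0$, then also $\nabla v_n(0,\cdot)\to\nabla V(0,\cdot)$ in $L^2_{\rm loc}$.
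\end{prop}

\begin{proof}
Put $G^n_\pm(u):=\rho_n^{1/2}G_\pm(t_n+\rho_nu)$ and $H_n:=h(\rho_nr,v_n)-v_n/4$. By \eqref{ray},
\begin{equation}\label{rayn}
D_\pm v_n=r^{1/2}G^n_\pm(t\mp r)+I_\pm[H_n].
\end{equation}
The $G_\pm^n$ are bounded in $L^2(\R)$ and tend weakly to zero, while $v_n$ and $H_n$ are uniformly bounded. Hence $\nabla v_n(t,\cdot)$ is bounded in $L^2_{\rm loc}$, uniformly in $t$. So the $v_n$ are locally equicontinuous, and a subsequence converges to a bounded function $V$. By \eqref{h}, $V$ solves the stated equation and $H_n$ converges locally uniformly to some $H_\infty$.

By dominated convergence, $I_\pm[H_n]\to I_\pm[H_\infty]$ pointwise and boundedly. Thus $D_\pm V=I_\pm[H_\infty]$, which proves \eqref{nonrad}. Also $\nabla v_n(t,\cdot)$ converges weakly to $\nabla V(t,\cdot)$ for each $t$. This gives the energy bound in (A) and (B), because the energy is scale invariant for $d=2$. Finally, if $\rho_n/t_n\to0$, then $G^n_\pm\to0$ strongly in $L^2_{\rm loc}$.
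\end{proof}

In the next section we show that $V$ is independent of $t$. The possible limits are therefore given by the following lemma.

\begin{lem}\label{static}
Let $V$ be a stationary non-radiative solution. In case {\rm(C)}, $V=0$. In case {\rm(B)}, $\Psi$ is a bubble or a constant in $\ZZ$. In case {\rm(A)} with $d=2$, $\Psi=0$. In case {\rm(A)} with $d\ge3$, $\Psi(\infty)=\xi$, and \eqref{WM} has at most one finite energy stationary solution with this limit.
\end{lem}

\begin{proof}
In case (C), $V$ is a bounded combination of $r^{\nu}$ and $r^{-\nu}$ on $(0,\infty)$. Otherwise let $x=\log r$, so that $\Psi_{xx}+(d-2)\Psi_x=f(\Psi)$. The quantity $L:=\frac12\Psi_x^2-F(\Psi)$ obeys $L_x=-(d-2)\Psi_x^2$.

If $d=2$, then $L$ is constant and integrable, so $L=0$. If $\Psi$ meets $\ZZ$, then $\Psi_x=0$ at that point and $\Psi$ is constant. If not, the bounded function $\Psi$ solves $\Psi_x=\pm\ell|g(\Psi)|$ and is a bubble.

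Let $d\ge3$. Boundedness of $V$ gives $\Psi(\infty)=\xi$. For any finite energy stationary solution with this limit, the equation gives $\Psi_x\to0$ as well, so $L(x)=(d-2)\int_x^\infty\Psi_x^2$. If $\Psi$ is not constant, then $L>0$, and $\Psi$ is strictly monotone. This settles $\xi=0$. If $\xi\ne0$, then $(\Psi,\Psi_x)$ lies on the branch of the stable manifold of the saddle $(\xi,0)$ selected by the sign of $\xi$. Two such solutions differ by a translation in $x$. By monotonicity and the boundary condition, the translation is trivial.
\end{proof}

\section{The rigidity argument}

This section is devoted to the following Liouville theorem.

\begin{prop}[Rigidity]\label{rigid}
Every non-radiative solution of type {\rm(A)}, {\rm(B)} or {\rm(C)} is independent of $t$.
\end{prop}

We begin with three elementary estimates. For $T>r_0$ and $S\ge0$ let
\[
\Omega(T,S):=\{(t,r): r\ge T,\ |t|\le r+ST\}.
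\]
This set contains both outward rays from each of its points. Call a locally Lipschitz function $z$ on $\R\times(r_0,\infty)$ \emph{admissible} if $|z|+r|\nabla z|$ is bounded on every $\Omega(T,S)$.

\begin{lem}\label{three}
Let $q$ be bounded and continuous, let $z$ be an admissible solution of $z_{tt}-z_{rr}-z_r/r+qz/r^2=0$, and set $H:=(q-\frac14)z$.
\begin{itemize}
\item[(i)] $D_\pm z=I_\pm[H]$. Hence $z\in C^1$, and $r|\nabla z(t,r)|$ is at most $C$ times the supremum of $|z|$ over the two outward rays from $(t,r)$.
\item[(ii)] $\sup_{\Omega(T,S)}|z|\le\exp(CS)\sup_{\Omega(T,0)}|z|$.
\item[(iii)] Let $r_0<r<T$ and $\Delta:=\{(t',s):r\le s\le T,\ |t'-t|\le s-r\}$. Suppose that, for some $\beta\ge1$ and $K\ge0$,
\[
|H|\le(\beta^2-\tfrac14)|z|+K|z|^3\text{ on }\Delta,\qquad |z|+T|z_r|\le m\text{ on }\Delta\cap\{s=T\}.
\]
Then $|z(t,r)|\le(4+2\sqrt K\sup_\Delta|z|)\,m\,(T/r)^\beta$.
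\end{itemize}
The constant $C$ depends only on $\sup|q|$.
\end{lem}

\begin{proof}
(i) As in Lemma \ref{rad}, $r^{-1/2}(D_\pm z-I_\pm[H])$ is a function of $t\mp r$. It is $O(r^{-1/2})$ on each $\Omega(T,S)$, so it vanishes.

(ii) Let $M(S):=\sup_{\Omega(T,S)}|z|$. By (i), $T|z_t|\le CM(S)$ on $\Omega(T,S)$. Integration in $t$ from $|t|=r$ gives $M(S)\le M(0)+C\int_0^SM$. Now apply Gronwall's inequality.

(iii) Let $Z(\rho):=\max_{|t'-t|\le\rho-r}|z(t',\rho)|$. We apply d'Alembert's formula to $r^{1/2}z$, with $r$ in the role of time and data at $r=T$. For $r\le\rho\le T$ it gives
\begin{equation}\label{volterra}
\rho^{1/2}Z(\rho)\le2mT^{1/2}+\int_\rho^T(s-\rho)s^{-3/2}\big[(\beta^2-\tfrac14)Z+KZ^3\big](s)\,ds.
\end{equation}
Set $X(\rho):=2m(T/\rho)^\beta$. If $KX(r)^2>1$, the claim is trivial. Otherwise $Y:=X+KX^3$ satisfies $Y\le2X$ on $[r,T]$, and
\[
\rho^{3/2}(\rho^{1/2}Y)''=(\beta^2-\tfrac14)Y+8\beta^2KX^3\ge(\beta^2-\tfrac14)Y+KY^3.
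\]
Since $\rho^{1/2}Y$ is nonincreasing, Taylor's formula at $T$ shows that $Y$ satisfies the reverse of \eqref{volterra}. Gronwall's inequality for $(Z-Y)_+$ yields $Z\le Y\le2X$.
\end{proof}

Let $\mathsf T_\ell$ be the Chebyshev polynomial, $\mathsf T_\ell(\cos\theta)=\cos\ell\theta$. When $\nu=\ell$, Chebyshev's equation says that $\mathsf T_\ell(t/r)$ solves \eqref{vlin}. So do the functions
\[
\phi_j(t,r):=\p_t^j\big[\mathsf T_\ell(t/r)\big]=r^{-j}\mathsf T_\ell^{(j)}(t/r),\qquad0\le j\le\ell.
\]

\begin{lem}\label{poly}
Let $\phi$ be an admissible solution of \eqref{vlin} on $\R\times(0,\infty)$. Then $\phi$ is a polynomial in $t$. If it is bounded for $r\ge1$, then $\phi=cr^{-\nu}$. If $d=2$, it is a linear combination of $\phi_0,\dots,\phi_\ell$.
\end{lem}

\begin{proof}
Differentiate $D_\pm\phi=(\nu^2-\frac14)I_\pm[\phi]$ repeatedly in $t$. By induction, each $\p_t^j\phi$ is an admissible solution, and $|\p_t^j\phi|+r|\nabla\p_t^j\phi|\le C_{j,S}r^{-j}$ on $\Omega(1,S)$. Fix $(t,r)$ and take $S=|t|$. Lemma \ref{three}(iii) gives $|\p_t^j\phi(t,r)|\le CT^{-j}(T/r)^\nu$ for all large $T$. Hence $\p_t^j\phi=0$ for $j>\nu$.

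The leading coefficient of the polynomial $\phi$ is a stationary solution, bounded at infinity, and so a multiple of $r^{-\nu}$. This proves the second assertion. For $d=2$, $\phi_j$ is admissible and has degree $\ell-j$ in $t$, with leading coefficient a nonzero multiple of $r^{-\ell}$. The last assertion follows by induction on the degree.
\end{proof}

This proves Proposition \ref{rigid} in case (C). For the rest of the section $V$ is of type (A) or (B). If $d=2$, we first identify its value at infinity.

\begin{lem}\label{vacuum}
Let $d=2$. There is $\xi'\in\ZZ$ such that $\Psi(t,r)\to\xi'$ as $r\to\infty$, uniformly for $|t|\le r$, and
\begin{equation}\label{L2}
\int_2^\infty\!\int_0^\pi|\Psi(r\cos\theta,r)-\xi'|^2\,d\theta\,\frac{dr}r<\infty.
\end{equation}
\end{lem}

\begin{proof}
Lemma \ref{three}(i) applies to $V$ with $q=h(r,V)/V$. As $H=h-V/4$ has a bounded continuous $t$-derivative, we may differentiate (i) in $t$. Together with the equation this shows that $V\in C^2$.

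Let $e$ be the energy density of $\Psi$ and $P:=r\Psi_t\Psi_r$, so that $e_t=P_r$. For $|c|\le1$,
\[
\frac{d}{dr}\int_0^{cr}P(t,r)\,dt=(e+cP)(cr,r)-e(0,r).
\]
The integral on the left is bounded, since $|P|\le C/r$. Moreover $e+cP\ge F(\Psi)/r$. Hence $F(\Psi(r\cos\theta,r))$ is integrable over $(2,\infty)\times(0,\pi)$ with respect to $d\theta\,dr/r$. By \eqref{nonrad} it is Lipschitz in $(\log r,\theta)$, so it tends to zero uniformly. The set $\ZZ$ is discrete, so $\Psi$ has a limit $\xi'\in\ZZ$. Finally, $F(x)\simeq(x-\xi')^2$ near $\xi'$.
\end{proof}

When $d=2$ we rename $\xi'$ as $\xi$ for the rest of this section, and redefine $V=\Psi-\xi$ and $h$ accordingly. Set
\[
a(T):=\sup_{\Omega(T,0)}|V|\quad(d=2),\qquad a(T):=\sup_{t\in\R,\ r\ge T}|V|\quad(d\ge3).
\]
In both cases $a$ is nonincreasing and $T^{-\al}a(T)\to0$.

\begin{lem}\label{bounds}
$V$ is $C^2$, $r^2|\nabla^2V|$ is bounded, and $V_t$ satisfies the hypotheses of Lemma \ref{three} with $q=h_v(r,V)$. For $T>r_0$, $r>r_0$ and $|t|\le r+ST$,
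\begin{equation}\label{key}
|V|+r|\nabla V|+r^2|\nabla^2V|\le C_S\,a(T)\max(1,T/r)^\nu.
\end{equation}
If $d\ge3$, this holds for all $t$, with a fixed constant.
\end{lem}

\begin{proof}
As in the last proof, $D_\pm V_t=I_\pm[(h_v-\frac14)V_t]$. With the equation, this gives the first sentence. The bound for $|V|$ follows from Lemma \ref{three}(ii) if $r\ge T$. If $r<T$, it follows from (i) and (iii) with $\beta=\nu$, using \eqref{h}; the base of the triangle lies in $\Omega(T,S)$.

The region $|t|\le r+ST$ contains its outward rays, and the right-hand side of \eqref{key} is nonincreasing in $r$. So (i), applied first to $V$ and then to $V_t$, bounds $\nabla V$ and $\nabla V_t$. The equation bounds $V_{rr}$. For $d\ge3$, use translation invariance in $t$.
\end{proof}

If $a(T)=0$ for some $T$, then $V=0$ by \eqref{key}. Assume therefore that $a>0$. Let $T_n\to\infty$, and let $\tau_n\in\R$ be arbitrary if $d\ge3$, and zero if $d=2$. By \eqref{key}, a subsequence of
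\[
a(T_n)^{-1}V(\tau_n+T_nt,\,T_nr)
\]
converges in $C^1_{\rm loc}(\R\times(0,\infty))$. We call the limit $\phi$ a \emph{blow-down} of $V$. It is admissible, $|\phi(0,1)|\le1$, and by \eqref{h} it solves \eqref{vlin}.

\begin{lem}\label{blowdown}
Every blow-down is a multiple of $r^{-\nu}$.
\end{lem}

For $d\ge3$ a blow-down is bounded on $r\ge1$, so this is contained in Lemma \ref{poly}. The case $d=2$ is deferred to Section \ref{sec:two}. We first show how the lemma implies rigidity.

\begin{proof}[Proof of Proposition \ref{rigid}]
We claim that $a(2T)\le2^{1/2-\nu}a(T)$ for large $T$. If not, monotonicity of $a$ provides points $(t_n,2T_n)$ with $T_n\to\infty$ and
\[
|V(t_n,2T_n)|>2^{1/2-\nu}a(T_n),
\]
where $|t_n|\le2T_n$ if $d=2$. Take $\tau_n=t_n$ if $d\ge3$. We obtain a blow-down with $|\phi(t,2)|\ge2^{1/2-\nu}$ for some $t$. This is impossible, since $\phi=cr^{-\nu}$ with $|c|\le1$. The claim follows, and with it $a(T)\le CT^{1/2-\nu}$ for large $T$.

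Fix $(t,r)$, and consider $z=V_t$ in the wedge $\{(t',s):|t'-t|\le s-r\}$. By \eqref{key}, on the section $s=T\ge|t|$ of the wedge we have $|V|\le Ca(T)$ and
\[
|z|+T|z_r|\le Ca(T)/T\le CT^{-1/2-\nu}.
\]
By \eqref{h} there is $R>r$ such that $|h_v-\frac14|\le(\nu+\frac14)^2-\frac14$ on the part $s\ge R$ of the wedge. Apply Lemma \ref{three}(iii) at any point of this part, with $\beta=\nu+\frac14$ and $K=0$. It gives $|z|\le CT^{-1/4}$ for all large $T$, so $z$ vanishes there. One more application, with $m=0$ and a large $\beta$, gives $z(t,r)=0$.
\end{proof}

\subsection{Proof of Lemma \ref{blowdown} for $d=2$}\label{sec:two}

Here $\nu=\ell$ and $h(V)=f(\xi+V)$. By Lemma \ref{poly}, $\phi=\sum_{j=0}^\ell c_j\phi_j$. We have to show that $c_j=0$ for $j<\ell$.

\emph{Step 1: the resonant coefficient $c_0$ vanishes.} Define
\[
J[V](r):=\int_0^\pi r\,(\cos\theta\,V_t-V_r)(r\cos\theta,r)\cos\ell\theta\,d\theta,
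\]
and let $\tilde V(r,\theta):=V(r\cos\theta,r)$. The equation gives
\[
\frac{d}{dr}\big[r(\cos\theta\,V_t-V_r)(r\cos\theta,r)\big]=\cos\theta\,V_t-r\sin^2\theta\,V_{tt}-\frac{h(V)}r=-\frac{\tilde V_{\theta\theta}+h(\tilde V)}r.
\]
Since $\tilde V_\theta=0$ at $\theta=0,\pi$, two integrations by parts yield
\begin{equation}\label{J}
\frac{d}{dr}J[V]=-\frac1r\int_0^\pi\big(h(\tilde V)-\ell^2\tilde V\big)\cos\ell\theta\,d\theta.
\end{equation}
By \eqref{key}, $J[V](r)\to0$ as $r\to\infty$. Hence \eqref{h} and \eqref{L2} imply
\[
|J[V](T)|\le Ca(T)\int_T^\infty\!\int_0^\pi\tilde V^2\,d\theta\,\frac{dr}r=o(a(T)).
\]
Therefore $J[\phi](1)=0$.

The computation \eqref{J} also shows that $J[\phi_j]$ is constant in $r$. It is homogeneous of degree $-j$, so it vanishes for $j\ge1$. On the other hand, $x\mathsf T_\ell'-\ell\mathsf T_\ell$ has degree less than $\ell$, whence
\[
J[\phi_0]=\int_0^\pi2\cos\theta\,\mathsf T_\ell'(\cos\theta)\cos\ell\theta\,d\theta=\ell\pi.
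\]
Thus $c_0=0$, and we are done if $\ell=1$.

Let $\ell\ge2$, and suppose that $\phi$ depends on $t$. The function $r^\ell\phi$ is a polynomial in $(t,r)$. Its restriction $p(t)$ to $r=0$ has degree $\ell-\min\{j:c_j\ne0\}$, so
\begin{equation}\label{deg}
1\le\deg p\le\ell-1.
\end{equation}

\emph{Step 2: the virial inequality.} Put
\[
\eps_n:=a(T_n)^{1/\ell}\to0,\qquad\mu_n:=\eps_nT_n,\qquad U_n(s,y):=V(T_ns,\mu_ny),
\]
for $r_0/\mu_n<y\le1/\eps_n$. Then
\begin{equation}\label{Un}
\eps_n^2\p_s^2U_n-\p_y^2U_n-y^{-1}\p_yU_n+y^{-2}h(U_n)=0.
\end{equation}
By Lemma \ref{bounds}, for $|s|\le S$,
\begin{equation}\label{Ubd}
|U_n|+y|\p_yU_n|+y^2|\p_y^2U_n|\le C_S\min(1,y^{-\ell}).
\end{equation}
With $B:=\frac12r^2(V_t^2+V_r^2)-F(\Psi)$, one has the identity
\[
\p_t(r^2V_tV_r)=\p_rB-rV_t^2.
\]
We integrate it over $r_0<r<T_n$ against a nonnegative test function of $t$. In case (A), $\nabla V$ is continuous up to the boundary and $B(t,1)=\frac12V_r^2\ge0$. In case (B), $|B|\le re$ and the energy is bounded. So $B(\cdot,r)$ tends to zero in $L^1$ of any given bounded interval, along some sequence $r\to0$. At the outer boundary, $|B(t,T_n)|\le C_S\eps_n^{2\ell}$ for $|t|\le ST_n$. After rescaling we obtain, for $0\le\eta\in C_0^\infty(\R)$,
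\begin{equation}\label{virial}
\iint\eta\,y(\p_sU_n)^2\,dy\,ds\le\iint\eta'\,y^2\,\p_sU_n\,\p_yU_n\,dy\,ds+C_\eta\eps_n^{2\ell-2}.
\end{equation}
Since $\ell\ge2$, \eqref{Ubd} bounds $y^3(\p_yU_n)^2$ by a fixed integrable function of $y$. Replace $\eta$ by $\eta^2$ in \eqref{virial} and use Cauchy--Schwarz. The left-hand side is finite for each $n$, so we find
\begin{equation}\label{kin}
\int_{-S}^S\!\int y(\p_sU_n)^2\,dy\,ds\le C_S.
\end{equation}
In the original variables this says $\int_{-T_n}^{T_n}\int_{r_0}^{T_n}rV_t^2\,dr\,dt\le C\mu_n^2/T_n$. If $\mu_n$ had a bounded subsequence, then $V$, and hence $\phi$, would be stationary. So $\mu_n\to\infty$.

\emph{Step 3: the outermost bubble.} By \eqref{Ubd} and \eqref{kin}, the $U_n$ are locally equicontinuous on $\R\times(0,\infty)$. Along a subsequence $U_n\to U$ locally uniformly. By the bound on $\p_y^2U_n$, also $\p_yU_n\to U_y$ locally uniformly. By \eqref{Un}, each $U(s,\cdot)$ is a stationary solution, and it satisfies \eqref{Ubd}. As in Lemma \ref{static}, $\xi+U(s,\cdot)$ is either the constant $\xi$ or a bubble with limit $\xi$ at infinity. Near infinity $yU_y=-\ell U(1+O(U^2))$. So $\tilde p(s):=\lim_{y\to\infty}y^\ell U(s,y)$ exists, and it determines $U(s,\cdot)$.

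We claim that $\tilde p=p$ almost everywhere. Let $P_n:=\frac1{2\ell}y^\ell(\ell U_n-y\p_yU_n)$. By \eqref{Un},
\[
2\ell\,\p_yP_n=-\eps_n^2y^{\ell+1}\p_s^2U_n-y^{\ell-1}\big(h(U_n)-\ell^2U_n\big).
\]
Test this against $\eta\in C_0^\infty(\R)$ and move the $s$-derivatives onto $\eta$. By \eqref{h} and \eqref{Ubd}, for $0<\delta<1<R$ and large $n$,
\[
\Big|\int\eta(s)\big(P_n(s,\delta/\eps_n)-P_n(s,R)\big)\,ds\Big|\le C_\eta(\delta^2+R^{-2\ell}).
\]
As $n\to\infty$, $P_n(s,\delta/\eps_n)$ tends to $\frac1{2\ell}r^\ell(\ell\phi-r\phi_r)$ evaluated at $(s,\delta)$. This in turn tends to $p(s)$ as $\delta\to0$. Likewise $P_n(s,R)\to\tilde p(s)$ if we let $n\to\infty$ and then $R\to\infty$. All these limits are bounded on the support of $\eta$, and the claim follows.

\emph{Step 4: convexity.} On some half-line $s>s_0$ the polynomial $p$ has a fixed sign. There, by Step 3 and the continuity of $U$,
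\[
U(s,y)=\Phi\big(y/\Lambda(s)\big),\qquad\Lambda:=|p|^{1/\ell},
\]
where $\xi+\Phi$ is a fixed bubble. Let $b:=\int_0^\infty y^3\Phi'(y)^2\,dy\in(0,\infty)$. Since $U_s=-(\Lambda'/\Lambda)yU_y$,
\[
\int_0^\infty yU_s^2\,dy=b\Lambda'^2,\qquad\int_0^\infty y^2U_sU_y\,dy=-b\Lambda\Lambda'.
\]
Extend $y^{1/2}\p_sU_n$ and $y^{3/2}\p_yU_n$ by zero to all $y>0$. In $L^2([-S,S]\times(0,\infty))$ the first converges weakly by \eqref{kin}, and the second strongly by \eqref{Ubd}. So we may pass to the limit in \eqref{virial}. For $\eta\ge0$ supported in $(s_0,\infty)$ we get
\[
\int\eta\Lambda'^2\le-\int\eta'\Lambda\Lambda'=\int\eta(\Lambda'^2+\Lambda\Lambda'').
\]
Thus $\Lambda$ is convex on $(s_0,\infty)$. By \eqref{deg}, however, $\Lambda(s)\to\infty$ and $\Lambda(s)/s\to0$. No convex function has both properties. This contradiction proves Lemma \ref{blowdown}.\qed

\section{Convergence in the energy space}\label{sec:energy}

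We now prove Theorems \ref{main} and \ref{main2} together. By Proposition \ref{rigid}, every limit in Proposition \ref{compact} is one of the stationary solutions of Lemma \ref{static}. Take first $\rho_n\equiv1$. For $d\ge3$ the limit proves the existence of $Q_\xi$, since finite energy data exist for each $\xi$. As the limit is unique,
\begin{equation}\label{local}
\vec\psi(t)\to(Q_0,0)\quad\text{in }H^1\times L^2(1,R)\text{ for each }R,
\end{equation}
where $Q_0$ denotes $Q_\xi$ if $d\ge3$, and $0$ if $d=2$. Put $\xi_0:=Q_0(\infty)$. Next we treat the region $r\gtrsim t$.

\begin{lem}\label{outer}
For every $c>0$, as $t\to\infty$,
\[
\sup_{r\ge ct}|v(t,r)|\to0,\qquad\int_{ct}^\infty\delta_{G_+}[\psi-\xi]\,dr\to0.
\]
\end{lem}

\begin{proof}
By \eqref{fsp}, the energy in $r\ge2t$ tends to zero. Hence $v\to0$ uniformly there, by \eqref{Gamma} if $d=2$ and by Cauchy--Schwarz if $d\ge3$. In particular $r^{d-3}(\psi-\xi)^2\le Ce$ there. Since $G_+\in L^2$, both assertions hold on $r\ge2t$.

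Now let $t_n\to\infty$ and apply Proposition \ref{compact} with $\rho_n=t_n$. The limit is stationary and vanishes for $r\ge2$, so it is zero. Thus $v_n\to0$ locally uniformly, and $I_\pm[H_n]\to0$ pointwise and boundedly. By \eqref{rayn},
\[
r^{(d-1)/2}(\psi_t\mp\psi_r)(t_n,r)-G_\pm(t_n\mp r)\to0\quad\text{in }L^2(ct_n,2t_n).
\]
Finally, $G_-(t_n+\cdot)\to0$ in $L^2(1,\infty)$.
\end{proof}

Let $\fy$ be the linear wave of Lemma \ref{linwave} with $G=G_+$. The two lemmas give, for every $0<c<\frac12$,
\begin{equation}\label{ext}
\|\vec\psi-(\xi,0)-\vec\fy\|_{\HH(r>t/2)}+\|\vec\fy\|_{\HH(r<t/2)}+\int_{ct}^{t/2}e\,dr\to0,
\end{equation}
\begin{equation}\label{Estar}
\int_1^{t/2}e\,dr\to\E_*:=\E(\vec\psi)-\tfrac12\|\vec\fy\|_\HH^2.
\end{equation}

It remains to describe the region $r<t/2$. Given $N\ge0$, scales $\la_j(t)$ and a large $R$, we divide it into \emph{cores}
\[
\mathcal C_0:=[1,R],\qquad\mathcal C_j:=[\la_j/R,R\la_j]\quad(1\le j\le N),
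\]
and the complementary intervals $\mathcal N_0,\dots,\mathcal N_N$, the \emph{necks}, numbered from left to right.

\begin{lem}\label{scales}
There exist $N\ge0$, points $\xi_1,\dots,\xi_N\in\ZZ$, bubbles $Q_j$ from $\xi_{j-1}$ to $\xi_j$, and $C^1$ scales $1\ll\la_1\ll\dots\ll\la_N\ll t$ with the following properties. One has $\xi_N=\xi$, and $N=0$ if $d\ge3$. For $1\le j\le N$,
\begin{equation}\label{core}
\big(\psi(t,\la_j\cdot),\la_j\psi_t(t,\la_j\cdot)\big)\to(Q_j,0)\quad\text{in }H^1_{\rm loc}\times L^2_{\rm loc}(0,\infty),
\end{equation}
and for $0\le j\le N$,
\begin{equation}\label{neck}
\lim_{R\to\infty}\limsup_{t\to\infty}\ \sup_{\mathcal N_j}|\psi(t)-\xi_j|=0.
\end{equation}
\end{lem}

\begin{proof}
For $d\ge3$ this follows from $|\psi-\xi|\le Cr^{-\al}$. Let $d=2$, and write $\bar\psi(t,r):=r^{-1}\int_r^{2r}\psi(t,s)\,ds$. This average is $C^1$. Locally uniform convergence of functions of $r$ implies $C^1_{\rm loc}$ convergence of their averages.

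Let $\mathcal M$ be the set of midpoints between consecutive points of $\ZZ$. If $Q$ is a bubble, then $\bar Q'\ne0$, and $\bar Q$ takes a value in $\mathcal M$ exactly once. Call $Q$ normalized if this happens at $r=1$. A normalized bubble is determined by $\bar Q(1)$ and the sign of $\bar Q'$.

Let $\Sigma:=\{(t,r):\bar\psi(t,r)\in\mathcal M\}$. If $(t_n,r_n)\in\Sigma$ and $t_n\to\infty$, then $1\ll r_n\ll t_n$, by \eqref{local} and Lemma \ref{outer}. Along a subsequence, $\psi(t_n,r_n\cdot)$ converges in the sense of \eqref{core}, and the limit must be a normalized bubble. Hence, for large $t$, we have $2<r<t$ and $\bar\psi_r\ne0$ on $\Sigma$.

The projection of $\Sigma$ to the $t$-axis is therefore a proper local diffeomorphism for large $t$. So $\Sigma$ consists of finitely many $C^1$ graphs $\la_1<\dots<\la_N$. Along each of them, $\bar\psi$ and the sign of $\bar\psi_r$ are constant. The limiting bubble $Q_j$ is thus independent of the sequence, which proves \eqref{core}. As $\bar Q_j$ crosses $\mathcal M$ only once, and transversally, $\la_{j+1}/\la_j\to\infty$.

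Suppose that $t_n,r_n\to\infty$, that $|\log(r_n/\la_j(t_n))|\to\infty$ for each $j$, and that $\psi(t_n,r_n)$ stays away from $\ZZ$. A subsequence of $\psi(t_n,r_n\cdot)$ then converges to a bubble. This produces a point of $\Sigma$ at time $t_n$ and at a radius comparable to $r_n$, a contradiction. Consequently $\operatorname{dist}(\psi,\ZZ)\to0$ uniformly on the necks, as $t\to\infty$ and then $R\to\infty$. Each neck is connected, so $\psi$ is close to a single point of $\ZZ$ on it. Evaluation at the ends of the necks gives $Q_1(0)=0$, $Q_j(\infty)=Q_{j+1}(0)$ and $Q_N(\infty)=\xi$, or $\xi=0$ if $N=0$.
\end{proof}

\begin{lem}\label{noneck}
$\E_*=\sum_{j=0}^N\E(Q_j)$, and $\lim_{R\to\infty}\limsup_{t\to\infty}\sum_j\int_{\mathcal N_j}e\,dr=0$.
\end{lem}

\begin{proof}
By \eqref{local}, \eqref{Estar} and \eqref{core}, for fixed $R$ the total energy in the necks has a limit $\E_R\ge0$ as $t\to\infty$. As $R\to\infty$, $\E_R$ decreases to $\E_\infty:=\E_*-\sum_j\E(Q_j)\ge0$. We must show that $\E_\infty=0$.

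Write $e=e_0+e_1+e_2$, where $e_0=\frac12r^{d-1}\psi_t^2$, $e_1=\frac12r^{d-1}\psi_r^2$ and $e_2=r^{d-3}F(\psi)$. Let $\gamma:=(d-1)/(2\kappa)$. Multiplying \eqref{WM} by $r^{d-1}(r\psi_r+\gamma f(\psi))$ gives $\p_tX=\p_rY-Z$, with
\begin{align*}
X&:=r^{d-1}\psi_t\big(r\psi_r+\gamma f(\psi)\big),\\
Y&:=r(e_0+e_1-e_2)+\gamma r^{d-1}\psi_rf(\psi),\\
Z&:=d\,e_0-(d-2)(e_1+e_2)+2\gamma f'(\psi)(e_1-e_0)+(d-1)g'(\psi)^2e_2.
\end{align*}
We have $|X|+|Y|\le Cre$ and $|Z|\le Ce$. On $\ZZ$ one has $2\gamma f'=d-1$ and $g'^2=1$, and with these values the expression for $Z$ reduces to $e$. Hence $Z\ge e/2$ wherever $\psi$ is close to $\ZZ$.

Let $\chi_0$ be smooth, zero near $r=1$ and one for $r\ge2$. Let $\chi_1$ be smooth, one on $[0,\frac14]$ and zero on $[\frac12,\infty)$. Integrate the identity against $\chi_0(r)\chi_1(r/T)$ over $T\le t\le2T$. By \eqref{ext}, $\int_1^{t/2}re\,dr=o(t)$, so the terms at $t=T$ and $t=2T$ are $o(T)$. The region $T/4\le r\le t/2$ also contributes $o(T)$. Therefore
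\begin{equation}\label{avg}
\frac1T\int_T^{2T}\Theta(t)\,dt\to0,\qquad\Theta(t):=\int_1^{t/2}(\chi_0Z+\chi_0'Y)\,dr.
\end{equation}

For a stationary solution, $Z=\p_rY$. If its energy is finite, then $Z$ and $Y/r$ are integrable. So $Y\to0$ at infinity, and for a bubble also at zero. By \eqref{local} and \eqref{core}, the contribution of the cores to $\Theta(t)$ converges to
\[
Y[Q_0](R)+\sum_{j=1}^N\big(Y[Q_j](R)-Y[Q_j](1/R)\big),
\]
which tends to zero as $R\to\infty$. By \eqref{neck}, for large $R$ and $t$ the necks contribute at least half of their energy. It follows that $\liminf_{t\to\infty}\Theta(t)\ge\E_\infty/2$, and \eqref{avg} forces $\E_\infty=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Existence and uniqueness of $Q_\xi$ were shown above and in Lemma \ref{static}. Let
\[
\mathcal Q(t,r):=Q_0(r)+\sum_{j=1}^N\big(Q_j(r/\la_j(t))-\xi_{j-1}\big).
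\]
For fixed $R$, the $\HH$ norm of $\vec\psi-(\mathcal Q,0)$ over the cores tends to zero. This follows from \eqref{local}, \eqref{core} and the separation of scales.

By \eqref{neck}, $\|\vec\psi-(\xi_j,0)\|_{\HH(\mathcal N_j)}^2\le C\int_{\mathcal N_j}e$ for large $R$ and $t$. The norm $\|(\mathcal Q-\xi_j,0)\|_{\HH(\mathcal N_j)}$ is bounded by tails of the $Q_i$, which vanish as $R\to\infty$. Lemma \ref{noneck} now gives
\[
\|\vec\psi-(\mathcal Q,0)\|_{\HH(r<t/2)}\to0.
\]
Since $\la_N\ll t$, also $\|(\mathcal Q-\xi,0)\|_{\HH(r>t/2)}\to0$. Together with \eqref{ext}, this proves that $\vec\psi=(\mathcal Q,0)+\vec\fy+o_\HH(1)$. The energy identity is \eqref{Estar} combined with Lemma \ref{noneck}.
\end{proof}

\end{document}
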